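\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wtO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\title{Approximating the Permanent in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give three algorithms for weighted matchings in a bipartite graph with $n$ vertices on each side.
\begin{enumerate}[label=(\roman*),leftmargin=*]
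\item \textbf{A subcubic FPRAS for the permanent.} The permanent of any nonnegative matrix can be estimated within relative error $\varepsilon$ in $\wtO(n^{5/2}+n^2/\varepsilon^2)$ time. The best previous bound was $\wtO(n^3/\varepsilon^2)$.
\item \textbf{Subcubic sampling.} A weighted random perfect matching can be sampled approximately in $\wtO(n^{5/2})$ time.
\item \textbf{Matchings at large activity.} The monomer--dimer partition function can be estimated in $\wtO(n^2/\varepsilon^2)$ time, with polylogarithmic dependence on the activity. For the classical dense permanents this is near-linear in the input size at constant accuracy.
\end{enumerate}
The analytic tool is a transport--information inequality for Jerrum--Sinclair dynamics, which lets us anneal without mixing. The algorithmic tool is an entropic analogue of Dijkstra's algorithm. It locates exponentially unlikely augmenting paths using only polylogarithmically many samples.
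\end{abstract}

\tableofcontents

\section{Introduction}

Let $w$ be a nonnegative matrix, viewed as edge weights between its rows and columns. A matching $M$ has weight $w(M)=\prod_{ua\in M}w_{ua}$. The monomer--dimer partition function and, for square $w$, the permanent are
\[
 Z(w)=\sum_{M}w(M),\qquad \per(w)=\sum_{M\text{ perfect}}w(M).
\]
Write $\mu_w$ and $\nu_w$ for the corresponding laws on all matchings and on perfect matchings.

Computing the permanent is \#P-hard \cite{Valiant}, and approximating it is a central problem of Markov chain Monte Carlo. Jerrum and Sinclair \cite{JS} gave a fully polynomial randomized approximation scheme (FPRAS) for dense $0/1$ matrices. Jerrum, Sinclair, and Vigoda \cite{JSV} gave one for all nonnegative matrices.

\paragraph{Approximating the permanent.}
The running time has since fallen to $\wtO(n^7)$ \cite{BSVV}, to $\wtO(n^6)$ \cite{CVY}, and recently to $\wtO(n^3/\varepsilon^2)$ in work of Chen, Guo, Vigoda, and Yang \cite{CGVY}. These algorithms pass through about $n$ temperatures and relearn their hole weights at each one. The last of them spends $\wtO(n^2)$ time per temperature, essentially the time needed to read the matrix. \emph{Can the permanent be approximated in subcubic time?}

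It can. At constant accuracy our bound matches, up to logarithms, the time that the Hopcroft--Karp algorithm \cite{HK} takes to find one perfect matching in a dense graph.

\begin{theorem}[Subcubic FPRAS]\label{thm:count}
There is a randomized algorithm that, given a nonnegative $n\times n$ matrix $A$ and $0<\varepsilon\le1/2$, runs in time $\wtO(n^{5/2}+n^2/\varepsilon^2)$ and returns $\widehat P$ with
\[
 \Prb\bigl((1-\varepsilon)\per(A)\le\widehat P\le(1+\varepsilon)\per(A)\bigr)\ge3/4.
\]
\end{theorem}

The saving over \cite{CGVY} is a factor $\sqrt n$ at constant accuracy and a factor $n$ when $\varepsilon\le n^{-1/4}$. The notation $\wtO$ hides polylogarithmic factors in $n$ and the inverse error parameters. In Theorems~\ref{thm:count} and~\ref{thm:sample} it also hides one factor $\log\log(4\kappa)$, where $\kappa$ is the largest ratio of two positive entries of $A$.

\paragraph{Sampling perfect matchings.}
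Once their weights are learned, Chen et al.\ generate each perfect matching in $\wtO(n^2)$ time. Their first sample still takes cubic time.

\begin{theorem}[Subcubic sampling]\label{thm:sample}
Given a nonnegative $n\times n$ matrix $A$ with $\per(A)>0$ and $0<\delta\le1/2$, a perfect matching within total variation distance $\delta$ of $\nu_A$ can be generated in expected time $\wtO(n^{5/2})$.
\end{theorem}

\paragraph{Matchings at large activity.}
Miao and Yin \cite{MY} estimate the monomer--dimer partition function of any graph in $\wtO_\lambda(n^2/\varepsilon^2)$ time at fixed activity $\lambda$. They ask how good the dependence on $\lambda$ can be, since perfect matchings are the limit $\lambda\to\infty$. \emph{Does the quadratic bound survive as the activity grows?}

On bipartite graphs it does, with only a polylogarithmic loss.

\begin{theorem}[Matchings at arbitrary activity]\label{thm:md}
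Let $w$ have at most $n$ rows and $n$ columns and entries in $[0,\Lambda]$, where $\Lambda\ge2$. With error probability or total variation error at most $\delta$, one can
\begin{enumerate}[label=\textup{(\roman*)}]
\item estimate $Z(w)$ within relative error $\varepsilon$ in expected time $\wtO(n^2/\varepsilon^2)$;
\item sample from $\mu_w$ in expected time $\wtO(n^2)$;
\item estimate all probabilities $p_v=\mu_w(v\text{ is unmatched})$ within a factor two in expected time $\wtO(n^2)$.
\end{enumerate}
Here $\wtO$ also hides a power of $\log\Lambda$.
\end{theorem}

\begin{corollary}[Dense permanents in near-linear time]\label{cor:dense}
For a bipartite graph with $n$ vertices on each side, the number of perfect matchings can be estimated within relative error $\varepsilon$, with probability $3/4$, in time
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\wtO(n^2/\varepsilon^2)$ if near-perfect matchings outnumber perfect ones by at most a fixed polynomial factor, in particular if the minimum degree is at least $n/2$;
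\item $\wtO(n^2\sqrt{n/d}+n^2/\varepsilon^2)$ if the graph is $d$-regular.
\end{enumerate}
\end{corollary}

\subsection{A general balancing theorem}

A \emph{scaling} of a matrix multiplies its rows and columns by positive numbers. This leaves $\nu_w$ unchanged and multiplies the permanent by a known factor, but it changes $\mu_w$.

\begin{definition}[Balanced matrix]
The \emph{deficit} of a square matrix $w$ is
\[
 \Phi(w)=\log\frac{Z(w)}{\per(w)}=-\log\mu_w(M\text{ is perfect}).
\]
A matrix of order at most $n$ is \emph{bounded} if its entries are at most $10^8n^2$. It is \emph{balanced} if it is bounded and $\Phi(w)\le\log2$.
\end{definition}

For a balanced matrix, Theorem~\ref{thm:md} already counts and samples perfect matchings. The main task is to find a balanced scaling.

\begin{theorem}[Balancing]\label{thm:balance}
Let $A$ be an $n\times n$ matrix with entries in $[\eta,1]$, where $\log(1/\eta)=\wtO(n)$. Given a bounded scaling $w$ of $A$ and a number $\Phi_0\ge\max\{1,\Phi(w)\}$, a balanced scaling of $A$ can be found with high probability in time $\wtO(n^2\sqrt{\Phi_0})$.
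\end{theorem}

The dual variables of one assignment problem give $\Phi_0=O(n\log n)$. This is the source of the exponent $5/2$.

\subsection{Technical overview}

\paragraph{Annealing without mixing.}
We multiply all activities by a common factor that grows from nearly zero to one, while running a Jerrum--Sinclair chain with learned rates. The target law then moves only in the direction of the observable $|M|$. Its fluctuations can be routed along the alternating paths of two independent matchings. These paths are disjoint, so their total length is $O(n)$ at every activity. This gives a transport--information inequality, and with it Gaussian tails for the logarithm of the importance weight. Bipartiteness keeps the mean jump rate $O(n)$.

\paragraph{A Hungarian method at positive temperature.}
Doubling the rows and columns that are often unmatched, and halving the others, lowers $\Phi$ in proportion to the expected number of unmatched vertices. After $\wtO(\sqrt n)$ rounds only $O(\sqrt n)$ unmatched vertices remain. We set them aside, balance the rest, and reinsert them one row and one column at a time.

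\paragraph{Entropic shortest paths.}
One insertion can require exponentially large scaling factors, which doubling would take $n$ rounds to reach. We instead regard logarithms of ratios of permanents as directed distances between columns, and explore them in the order of Dijkstra's algorithm. Each layer is measured by a random walk restarted at the frontier. Restarts lose accuracy, but the sweep still halves the distance to be covered.

There may be $n$ layers, and we cannot afford a fresh sample for each. However, distant columns rarely lie on a common alternating cycle. A sample that has been inspected only in old layers is therefore almost fresh in the current one, and polylogarithmically many samples serve the whole sweep.

\subsection{Related work}

\paragraph{The permanent.}
The closest work is \cite{CGVY}. It uses $n$ hole weights as a column scaling, and refines them in $\wtO(n^2)$ steps of a sliding chain started from a sample. Our estimates in Lemmas~\ref{lem:ineq}(i) and~\ref{lem:probe} are of the same kind. Our saving comes from removing the $n$ temperatures from both learning and counting. The injections of Section~\ref{sec:switch} are variants of those in \cite{JS,JSV,BSVV}, and routing along a single alternating path is the idea behind the flows of \cite{CFJ,CVY}. The split into $\sqrt n$ bulk rounds and $\sqrt n$ single augmentations follows \cite{HK,GT}. Kudria, Luo, and Majid \cite{KLM} optimize an upper bound built from all matchings, for a much coarser deterministic approximation. An FPRAS for perfect matchings in general graphs was recently found by OpenAI \cite{OpenAI}; see also \cite{LM}.

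\paragraph{Learned dynamics and annealing.}
The chain in Section~\ref{sec:md} is the continuous-time proposal dynamics of \cite{MY}, with different vertex rates. Learning rates from monomer occupation times also comes from that paper. The estimator is that of Jarzynski and Neal \cite{Jar,Neal}. Guo, Tao, and Chen \cite{GTC} analyze it for diffusions through the transport cost of the annealing path, without a mixing assumption. The link between transport--information inequalities and Feynman--Kac bounds is developed in \cite{GLWY}.

\section{Preliminaries}

An unmatched vertex is called \emph{free}, and $J_v$ is the indicator that $v$ is free. We write $w_{ua}$ for the weight of the edge $ua$ whichever endpoint is the row. For any vertex $a$, put
\[
 y_a=1+\sum_u w_{ua}p_u,
\]
where $u$ ranges over the opposite side. When $\per(w)>0$, define for a row $u$ and columns $a,b$
\[
 g(u,b)=\frac{\per(w\text{ without row }u\text{ and column }b)}{\per(w)},
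 \qquad H(a,b)=\sum_u g(u,b)w_{ua}.
\]
Thus $H(a,b)$ is the factor by which the permanent changes when column $b$ is replaced by a copy of column $a$. In particular $H(b,b)=1$, and $H$ is unaffected by row scaling. We write $(H\sigma)(a)=\sum_bH(a,b)\sigma_b$.

\subsection{Switching alternating paths}\label{sec:switch}

\emph{Switching} a component of $M\oplus M'$ exchanges its $M$-edges and $M'$-edges. This preserves $w(M)w(M')$. Let $I_v$ indicate that $v$ is free in $M$ and matched in $M'$. In that case let $P_v$ be the path starting at $v$, and let $\ell_v\le n$ be its number of $M'$-edges. The path enters each of its vertices on the side opposite to $v$ along an $M'$-edge.

For independent $M,M'\sim\mu_w$ we have $\Cov(J_v,f)=\E[(J_v(M)-J_v(M'))f(M)]$. Switching the path at $v$ in the negative terms gives
\begin{equation}\label{eq:cov}
 \Cov(J_v,f)=\E\bigl[I_v\,(f(M)-f(M\oplus P_v))\bigr].
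\end{equation}

\begin{lemma}[Switching inequalities]\label{lem:switch}
The following hold, with $\per(w)>0$ in \textup{(c)} and \textup{(d)}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_x|\Cov(J_v,J_x)|\le2p_v$.
\item $y_ap_a\le1$, and $y_a\,\mu_w(v,a\text{ free})\le3p_v$ for $v,a$ on opposite sides.
\item $H(a,b)g(v,a)\le2g(v,b)$ and $H(c,a)H(a,b)\le2H(c,b)$.
\item $\Phi\le\sum_{u,b}g(u,b)\le e^\Phi-1$, and $p_u\le\sum_bg(u,b)\le e^\Phi p_u$ for every row $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Switching $P_v$ changes $J_x$ at two vertices, and $\E I_v\le p_v$. Apply \eqref{eq:cov}.

(b) If $P_u$ ends at a vertex $a$ on the opposite side, then $a$ is free in $M$. So $\Cov(J_u,J_a)\ge0$ by \eqref{eq:cov}, and
\[
 \sum_uw_{ua}p_up_a\le\sum_uw_{ua}\mu_w(u,a\text{ free})=1-p_a.
\]
For the second bound, fix $v,a$ and consider triples $(u,M,M')$ with $u$ free in $M$ and $v,a$ free in $M'$. Switch $P_u$ if it exists. It avoids $a$, so we can then add $ua$ to the second matching. The resulting pair has weight $w(M)w(M')w_{ua}$, and $v$ is free in one of its members. The map is injective, since $u$ is the partner of $a$ in the second member. Hence $\sum_uw_{ua}p_u\,\mu_w(v,a\text{ free})\le2p_v$. Now add $\mu_w(v,a\text{ free})\le p_v$.

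(c) Use the same injection when $M$ misses exactly $u,b$ and $M'$ misses exactly $v,a$. Either $u=v$, or $P_u$ ends at $v$ or $b$. In each case one member of the image is perfect and the other misses $v,b$. This proves the first bound. Multiply it by $w_{vc}$ and sum over $v$ for the second.

(d) Let $M'$ be perfect and let $u$ be a free row of $M$. Switching $P_u$ removes one free pair from $M$ and makes $u$ the only free row of $M'$. The map $(u,M,M')\mapsto(M\oplus P_u,M'\oplus P_u)$ is injective. Fixing $u$ gives $p_u\le\sum_bg(u,b)$. If $Z_k$ is the weight of matchings with $k$ free rows, we also get $kZ_kZ_0\le Z_{k-1}Z_1$. Thus $Z\le Z_0e^{Z_1/Z_0}$, where $Z_1/Z_0=\sum g(u,b)$. The other two bounds follow by discarding matchings with more than one free row.
\end{proof}

We say that a free vertex $u$ \emph{takes} $a$ when the edge at $a$, if any, is removed and $ua$ is inserted. To \emph{unwind} $P_v$, let $v$ take its $M'$-partner, let the vertex thus freed take its own $M'$-partner, and so on. This leads from $M$ to $M\oplus P_v$ in $\ell_v$ steps.

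\begin{lemma}[Encoding]\label{lem:encode}
Suppose that a step of this unwinding starts at $M_i$ and has $u$ take $a$. Then the multiset $\overline M=M+M'-M_i-\{ua\}$ is a matching in which $v$ and $a$ are free, and
\[
 w(M)w(M')=w(M_i)\,w_{ua}\,w(\overline M).
\]
The tuple $(M_i,u,a,\overline M)$ determines $M$, $M'$, $v$, and the step.
\end{lemma}

\begin{proof}
The multiset $\overline M$ agrees with $M$ on the part of $P_v$ from $v$ to $u$, and with $M'-ua$ elsewhere. That part of $P_v$ is the component of $u$ in $M_i\oplus\overline M$. It is a single vertex when $u=v$. Switching it and restoring $ua$ recovers $M$ and $M'$.
\end{proof}

\subsection{Time averages}

A finite continuous-time chain with generator $\cL$ and reversible law $\pi$ has Dirichlet form $\cE(f,f)=-\langle f,\cL f\rangle_\pi$. For a stationary trajectory $(M_t)$ and any function $\varphi$,
\begin{equation}\label{eq:average}
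 \Cov_\pi(\varphi,f)^2\le B\,\cE(f,f)\ \text{ for all }f
 \quad\Longrightarrow\quad
 \Var\Bigl(\frac1T\int_0^T\varphi(M_t)\,dt\Bigr)\le\frac{2B}T.
\end{equation}
Indeed, the hypothesis makes $\bar\varphi=\varphi-\E\varphi$ orthogonal to the kernel of $\cL$. Taking $f=(-\cL)^{-1}\bar\varphi$ gives $\langle\bar\varphi,(-\cL)^{-1}\bar\varphi\rangle\le B$. The left side is the integral of the autocovariance, which is nonnegative.

\subsection{Computational model}

Real arithmetic, comparisons, exponentials, logarithms, and uniform random draws have unit cost. We do not analyze bit complexity. Assume $n\ge2$ and fix $N\ge\max\{n,1/\varepsilon,1/\delta,10\}$, so that $\wtO$ hides powers of $\log N$. \emph{With high probability} means except with probability $N^{-C_0}$, for a constant $C_0$ as large as we wish. Other constants may depend on $C_0$.

A \emph{failure} is an event that we exclude with high probability, such as an inaccurate estimate or a disagreement between an approximate sample and a coupled exact one. The proofs bound the expected time before the first failure. Stopping at ten times this bound gives the worst-case times for counting. Stopping at $N^2$ times the bound gives the stated expected times.

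\section{Matchings at arbitrary activity}\label{sec:md}

We prove Theorem~\ref{thm:md}. Enlarge $N$ so that $N\ge\Lambda$.

Given positive \emph{guides} $\gamma_a$ on the vertices, consider the following chain. Each free vertex $u$ takes each $a$ on the opposite side at rate $w_{ua}\gamma_a$. Each edge $ua\in M$ is deleted at rate $\gamma_u+\gamma_a$. An insertion of $ua$ has total rate $w_{ua}(\gamma_u+\gamma_a)$, and the two directions of an exchange at $a$ share the factor $\gamma_a$. So the chain is reversible for $\mu_w$.

Call the guides \emph{valid} if $1/8\le\gamma_ay_a\le8$ for all $a$. The total jump rate $\rho(M)$ then satisfies
\begin{equation}\label{eq:rate}
 \E_{\mu_w}\rho\le\sum_a\gamma_ay_a\le16n,\qquad \max\rho=O(n^2\Lambda).
\end{equation}

\subsection{Two functional inequalities}

\begin{lemma}[Monomer and cardinality bounds]\label{lem:ineq}
Suppose the guides are valid, and put $V=|M|-\E|M|$. For every $f$,
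\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Cov(J_v,f)^2\le48\,n\,p_v^2\,\cE(f,f)$;
\item $(\E[Vf^2])^2\le32\,n\,\cE(f,f)\,\E[f^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_v=\E[I_v\sum_i(f(M_{i+1})-f(M_i))^2]$, where the sum runs over the unwinding of $P_v$. By Lemma~\ref{lem:encode}, the move in which $u$ takes $a$ from a state $M$ has coefficient at most $\mu_w(M)w_{ua}\,\mu_w(v,a\text{ free})$ in $S_v$. The encoding also determines $v$, so its coefficient in $\sum_vS_v$ is at most $\mu_w(M)w_{ua}p_a$. Its coefficient in $2\cE(f,f)$ is $\mu_w(M)w_{ua}\gamma_a$. Lemma~\ref{lem:switch}(b) therefore gives
\[
 S_v\le48p_v\,\cE(f,f),\qquad\sum_vS_v\le16\,\cE(f,f).
\]
By \eqref{eq:cov} and Cauchy--Schwarz, $\Cov(J_v,f)^2\le\E[I_v\ell_v]S_v\le np_vS_v$. This proves (i).

For (ii), write $V=-\frac12\sum_v(J_v-p_v)$ and apply \eqref{eq:cov} to $f^2$. Factoring the difference of squares and using Cauchy--Schwarz gives
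\[
 (\E[Vf^2])^2\le\frac14\Bigl(\sum_vS_v\Bigr)
 \sum_v\E\bigl[I_v\ell_v\bigl(2f(M)^2+2f(M\oplus P_v)^2\bigr)\bigr].
\]
The paths are disjoint and have two ends each, so $\sum_vI_v\ell_v\le2n$. In the terms containing $f(M\oplus P_v)$, switch $P_v$ first. They become the same kind of sum, with $M$-edges counted in place of $M'$-edges. The last factor is thus at most $8n\E[f^2]$.
\end{proof}

\subsection{Concentration along an annealing trajectory}

Let $L=C\log N$ for a large constant $C$. For $0\le t\le T$ put $\beta(t)=-L+Lt/T$ and $w_t=e^{\beta(t)}w$, and write $\mu_t,V_t,\cL_t,\cE_t$ for the associated objects. Start from $M_0\sim\mu_0$ and run the chain for $w_t$ at time $t$, with piecewise constant valid guides. Since $d\log Z(w_t)/dt=\beta'\E_{\mu_t}|M|$, the \emph{importance weight} is
\[
 W_t=\exp\Bigl(\int_0^t\beta'V_s(M_s)\,ds\Bigr)
 =\frac{Z(w_0)}{Z(w_t)}\exp\Bigl(\int_0^t\beta'|M_s|\,ds\Bigr).
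\]

\begin{lemma}[Importance weights]\label{lem:weight}
Put $\theta=2nL^2/T$. For all $t\le T$, all real $q$, and all $x\ge18\theta$,
\[
 \E[W_t\one_{\{M_t=M\}}]=\mu_t(M),\qquad
 \E W_t^q\le e^{(2q-1)^2\theta},\qquad
 \Prb(|\log W_t|\ge x)\le2e^{-x^2/(36\theta)}.
\]
\end{lemma}

\begin{proof}
Let $h_t(M)=\E[W_t^q\one_{\{M_t=M\}}]/\mu_t(M)$. The forward equation, reversibility, and $\partial_t\mu_t=\beta'V_t\mu_t$ give
\[
 \partial_th_t=\cL_th_t+(q-1)\beta'V_th_t,\qquad h_0=1.
\]
For $q=1$ the solution is $h_t=1$, which is the first claim. For general $q$, Lemma~\ref{lem:ineq}(ii) and maximization over the value of $\cE_t(h_t,h_t)$ give
\[
 \frac d{dt}\E_{\mu_t}h_t^2=-2\cE_t(h_t,h_t)+(2q-1)\beta'\E_{\mu_t}[V_th_t^2]
 \le4n(2q-1)^2\beta'^2\,\E_{\mu_t}h_t^2.
\]
Integrate, and use $\E W_t^q=\E_{\mu_t}h_t\le(\E_{\mu_t}h_t^2)^{1/2}$. For the tail bound, apply Markov's inequality with $q=\pm x/(18\theta)$, noting that $(2q-1)^2\le9q^2$ when $|q|\ge1$.
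\end{proof}

\subsection{Counting, sampling, and learning}

\begin{proof}[Proof of Theorem~\ref{thm:md}]
We have $1\le Z(w_0)\le\exp(n^2\Lambda e^{-L})$, so with high probability $M_0$ is empty. The algorithm starts there. Divide $[-L,0]$ into $O(L)$ intervals of length at most $\log2$, with endpoints $\beta_j$. Suppose first that valid guides, constant on each interval, are known.

\emph{Cost of a trajectory.} Take $T\ge CnL^3$ with $C$ large, so that $W_t\in[1/2,2]$ with high probability for each $t$. By Lemma~\ref{lem:weight} and \eqref{eq:rate},
\[
 \E\rho(M_t)\le2\E[W_t\rho(M_t)]+\Prb(W_t<1/2)\max\rho=O(n).
\]
For each interval, build prefix-sum tables of $w_{ua}\gamma_a$ in $O(n^2)$ time. A sum tree over the vertices then generates each jump in $O(\log n)$ time. Rates vary by at most a factor two within an interval, which is handled by rejection. A trajectory costs $\wtO(n^2+nT)$ in expectation.

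\emph{Counting.} The computable quantity $\widehat Z=\exp(\int_0^T\beta'|M_t|\,dt)$ equals $W_TZ(w)/Z(w_0)$. With $T=CnL^3/\varepsilon^2$, it has relative error at most $\varepsilon$ with high probability.

\emph{Sampling.} Take $T=CnL^3$, and use one trajectory to find $\widehat Z_*$ within a factor two of $Z(w)/Z(w_0)$. Run further independent trajectories, accepting $M_T$ with probability $\min\{1,\widehat Z/(4\widehat Z_*)\}$. Without the minimum, the accepted law would be exactly $\mu_w$ and the acceptance probability at least $1/8$. The minimum matters only when $W_T>2$. The mass affected is $\E[W_T\one_{\{W_T>2\}}]\le(\E W_T^2\,\Prb(W_T>2))^{1/2}$, an arbitrarily small power of $1/N$.

\emph{Learning.} Lemma~\ref{lem:switch}(a) gives $|d\log p_v/d\beta|\le1$. So factor-two estimates $\widehat p$ at $\beta_j$ yield guides
\[
 \gamma_a=\Bigl(1+e^{\beta_j}\sum_uw_{ua}\widehat p_u\Bigr)^{-1}
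\]
that are valid on $[\beta_j,\beta_{j+1}]$. At $\beta_0=-L$ take $\widehat p=1$. Given guides up to $\beta_{j+1}$, sample at $\beta_{j+1}$ as above and run the chain there for time $Cn$. By Lemma~\ref{lem:ineq}(i) and \eqref{eq:average}, the fraction of time during which $v$ is free is within a factor two of $p_v$ with probability at least $3/4$. Recording all these fractions costs $O(1)$ per jump. Medians over $O(\log N)$ independent runs give the estimates at $\beta_{j+1}$. The total cost is $\wtO(n^2)$, and the last stage proves (iii).
\end{proof}

\section{From matchings to the permanent}\label{sec:balance}

Theorem~\ref{thm:balance} follows from two procedures. We derive the main theorems from them first, and prove them in Sections~\ref{sec:descent} and~\ref{sec:insert}.

\begin{lemma}[Descent]\label{lem:descent}
Given a bounded square matrix $w$ with $\per(w)>0$ and $k\ge1$, one can find with high probability, in time $\wtO(n^2(1+\Phi(w)/k))$, a bounded scaling with $\sum_vp_v\le k$. For $k=1$ it is balanced.
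\end{lemma}

\begin{lemma}[Insertion]\label{lem:insert}
Let $A$ be as in Theorem~\ref{thm:balance}. Given a balanced scaling of a square submatrix, and one further row and column of $A$, a balanced scaling of the enlarged submatrix can be found with high probability in time $\wtO(n^2)$.
\end{lemma}

\subsection{Completing the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
Apply Lemma~\ref{lem:descent} with $k=\lceil\sqrt{\Phi_0}\rceil$, and call the result $w$. Sample from $\mu_w$ until the set $X$ of free vertices has size at most $2k$. Each trial succeeds with probability at least $1/2$. There are at most $(2n+1)^{2k}$ such sets, so with high probability the chosen one satisfies
\[
 \mu_w(\text{the free set is }X)\ge N^{-O(1)}(2n+1)^{-2k}.
\]
Deleting $X$ leaves a square submatrix of deficit
\[
 -\log\mu_w(\text{the free set is }X\mid X\text{ is free})=\wtO(k).
\]
Balance it by Lemma~\ref{lem:descent}. If it is empty, start instead from one entry scaled to $1$. Restore the at most $k$ deleted rows and columns by Lemma~\ref{lem:insert}. Each of the three stages costs $\wtO(n^2k)$.
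\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:count} and~\ref{thm:sample}]
Test whether $\per(A)=0$ by \cite{HK}. Otherwise give each positive entry the cost $-\lfloor\log_2(A_{ua}/\max A)\rfloor$. For integer costs of magnitude at most $B$, the Gabow--Tarjan algorithm \cite{GT} runs in $O(n^{5/2}\log(nB))$ time. It returns a perfect matching and vertex potentials whose sum on each edge exceeds its cost by at most one, and equals its cost on the matching. Scale each row and column by two to the power of its potential, and divide by four. Now all entries are at most $1$, and $\per(A)\ge4^{-n}$.

Raise every entry below $\eta=N^{-C_0}4^{-n}/n!$ to $\eta$. This adds at most $n!\,\eta\le N^{-C_0}\per(A)$ to the permanent, and changes $\nu_A$ by at most $N^{-C_0}$ in total variation. Since $Z(A)\le(n+1)^n$, the deficit is $O(n\log n)$. Theorem~\ref{thm:balance} gives a balanced scaling $w$ in time $\wtO(n^{5/2})$.

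To sample, draw from $\mu_w$ until the matching is perfect. If it uses an entry that was originally zero, return the Gabow--Tarjan matching instead. To count, put $\lambda=10/\varepsilon$. Lemma~\ref{lem:switch}(d) gives $\sum g\le1$ for $w$, and multiplying $w$ by $\lambda$ divides $g$ by $\lambda$. Hence $\Phi(\lambda w)\le\varepsilon/10$. Estimate $Z(\lambda w)$ within relative error $\varepsilon/2$ by Theorem~\ref{thm:md}, and undo the scalings.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $A$ be the biadjacency matrix. In (i), $\sum g\le\alpha$ for a known polynomial $\alpha$, and one can take $\alpha=n^2$ when the minimum degree is at least $n/2$ \cite{JS}. As above, it suffices to estimate $Z(\lambda A)$ for $\lambda=10\alpha/\varepsilon$.

In (ii), the theorem of \cite{DJPR} states that $Z(\lambda A)\le Z(\lambda\one_{d\times d})^{n/d}$. Lemma~\ref{lem:switch}(d) gives $Z(\lambda\one_{d\times d})\le d!\,\lambda^de^{d/\lambda}$. The van der Waerden bound \cite{Ego} gives $\per(A)\ge d^nn!/n^n\ge(d/e)^n$. Since $d!\le ed(d/e)^d$, we get $\Phi(nA)\le1+(n/d)\log(ed)$. Raising the zeros of $A$ to $\eta$ multiplies $Z(nA)$ by at most $(1+n\eta)^{n^2}\le2$. Now apply Theorem~\ref{thm:balance} and count as before.
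\end{proof}

\subsection{Descent on the deficit}\label{sec:descent}

\begin{proof}[Proof of Lemma~\ref{lem:descent}]
In each round, obtain factor-two estimates $\widehat p_v$ from Theorem~\ref{thm:md}. Stop if $\sum_v\widehat p_v\le k/2$. Otherwise $\sum_vp_v\ge k/4$. Call $v$ \emph{heavy} if $\widehat p_v\ge1/(1000n)$, and \emph{light} otherwise. Double the row or column of each heavy vertex, and halve that of each light vertex.

An entry grows only when both endpoints are heavy. In that case $w_{ua}p_up_a\le1$ by Lemma~\ref{lem:switch}(b), so the new entry is at most $4(2000n)^2$. The matrix stays bounded.

Put $z_v=1/2$ for heavy vertices and $z_v=2$ for light ones. Scaling each $v$ by $z_v^{-t}$ gives deficit
\[
 \Phi_t=\log\sum_Mw(M)\prod_{v\text{ free}}z_v^t-\log\per(w),
 \qquad\Phi_t'=\sum_vp_v(t)\log z_v.
\]
Lemma~\ref{lem:switch}(a) gives $p_v/4\le p_v(t)\le4p_v$ for $0\le t\le1$. The light vertices have total $p_v$ at most $1/250$. Therefore
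\[
 \frac{\Phi_1-\Phi_0}{\log2}\le-\frac14\Bigl(\sum_vp_v-\frac1{250}\Bigr)+\frac4{250}\le-\frac k{32}.
\]
The deficit is nonnegative, so there are $O(1+\Phi(w)/k)$ rounds. Finally, an imperfect matching has at least two free vertices. Hence $\sum_vp_v\le1$ implies $\Phi\le\log2$.
\end{proof}

\subsection{Inserting a row and a column}\label{sec:insert}

Call a positive square matrix \emph{normal} if its rows sum to one and $\eta^2/16\le H\le16$. Insertion uses the following procedure, proved in Section~\ref{sec:sweep}.

\begin{proposition}[Sweep]\label{prop:sweep}
Let $w$ be normal, of order at most $n$, and let $s$ be a positive probability vector on its columns. Given $O(\log^2N)$ independent samples from $\nu_w$, one can compute in time $\wtO(n^2)$ a positive function $\Gamma$ on the columns such that, with high probability, for all columns $b,c$ and rows $u$,
\[
 H(c,b)\Gamma(b)\le64\,\Gamma(c),\qquad
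 \frac{s_b}{\Gamma(b)}\le N^{O(1)},\qquad
 \Bigl(\sum_a\frac{w_{ua}}{\Gamma(a)}\Bigr)^{-1}\le N^{O(1)}\Bigl(\sum_bg(u,b)s_b\Bigr)^{1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
Write the enlarged matrix as
\[
 w^+=\begin{pmatrix}w&s'\\ s&\omega\end{pmatrix},
 \qquad\text{and put}\qquad
 D=\log\frac{\|s\|_1\|s'\|_1}{\sum_{u,b}s'_u\,g(u,b)\,s_b}.
\]
Scaling the new row or column does not change $D$. Scaling the old rows and columns does not change its denominator. We show how to pass from one balanced $w$ to another while replacing $D$ by at most $D/2+O(\log N)$.

\emph{Normalization.} Estimate the $p_u$ and put $h_a=\sum_u\widehat p_uw_{ua}$. By Lemma~\ref{lem:switch}(d), $h_a/(H\one)(a)\in[1/4,2]$. Divide each column $a$ by $h_a$, and then normalize the rows. The new value of $H(a,b)$ is $H(a,b)h_b/h_a$, which is at most $16$ by Lemma~\ref{lem:switch}(c). The product $H(a,b)H(b,a)$ is invariant under scaling, and it is at least $\eta^2$ for a matrix with entries in $[\eta,1]$. So the new matrix is normal.

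For balanced $w$ we have $\sum g\le1$ and $\sum_aw_{ua}g(u,a)=1$. Thus $H\one$ and the row sums of $w$ lie between $1$ and $N^{O(1)}$. All the factors just used are $N^{\pm O(1)}$, and $D$ changes by $O(\log N)$.

\emph{Halving.} Scale $s$ and $s'$ to sum to one, and apply Proposition~\ref{prop:sweep}. Its samples come from the preceding balanced scaling. Divide each column $a$ by $\Gamma(a)$, and normalize the rows again. The new $\|s\|_1$ is at most $N^{O(1)}$. By Cauchy--Schwarz, the new $\|s'\|_1$ is at most
\[
 N^{O(1)}\sum_us'_u\Bigl(\sum_bg(u,b)s_b\Bigr)^{1/2}\le N^{O(1)}e^{-D/2}.
\]
So $D$ becomes at most $D/2+O(\log N)$. Now $H\le64$ and the rows sum to one, which gives $\sum g=\sum H\le64n^2$. Multiplying the old rows by $128n^2$ makes $w$ balanced, by Lemma~\ref{lem:switch}(d).

\emph{Completion.} In a normal matrix every row $u$ has a column $a$ with $g(u,a)\ge1$. Lemma~\ref{lem:switch}(c) then gives $g\ge\eta^2/32$, so initially $D=\wtO(n)$. After $O(\log N)$ repetitions, $w$ is balanced and $0\le D=O(\log N)$. With $\|s\|_1=\|s'\|_1=1$,
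\[
 Z(w^+)\le(4+\omega)Z(w),\qquad\per(w^+)=(\omega+e^{-D})\per(w).
\]
If $\omega\le1$, then $w^+$ is bounded and $\Phi(w^+)\le D+\log10$. If $\omega>1$, dividing the new row by $\omega$ gives a bounded matrix of deficit at most $\log10$. Lemma~\ref{lem:descent} completes the insertion.
\end{proof}

\section{Entropic shortest paths}\label{sec:sweep}

We prove Proposition~\ref{prop:sweep}. Section~\ref{sec:labels} defines the labels computed by the sweep. Section~\ref{sec:probe} estimates them with a local chain, and Section~\ref{sec:reuse} shows that its starting samples can be reused.

Throughout, $w$ is normal and $\nu=\nu_w$. Let $K=N^{O(1)}$ be a sufficiently large power of two, with $K\ge100n^2$, and put $Q=K^2$. In this section the first index of $w_{ua}$ is always the row.

\subsection{The geometry of column ratios}

By Lemma~\ref{lem:switch}(c), $\log(1/H(c,b))$ behaves like a directed distance from $b$ to $c$. We need to know that this distance is nearly realized by paths, and that distant columns are nearly independent.

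Call an edge \emph{typical} if $\nu(ua\in M)=w_{ua}g(u,a)\ge1/K$. Since $w\le1$ and $\sum_ug(u,a)=\sum_cH(c,a)\le16n$, typical edges satisfy
\begin{equation}\label{eq:typical}
 g(u,a)\ge K^{-1},\qquad w_{ua}\ge K^{-2}.
\end{equation}
A sample from $\nu$ has only typical edges, except with probability $n^2/K$. Use one sample to label each row by its matched column. From now on every diagonal edge $aa$ is typical.

\begin{lemma}[Nearly shortest paths]\label{lem:path}
For columns $b\ne c$ there is a sequence $b=a_0,u_1,a_1,\dots,u_\ell,a_\ell=c$ of columns and rows such that, for every $j\ge1$, the edge $u_ja_{j-1}$ is typical and
\begin{equation}\label{eq:path}
 H(c,b)\le K\,g(u_j,b)\,w_{u_ja_j}\,H(c,a_j).
\end{equation}
\end{lemma}

\begin{proof}
Choose a row $v$ with probability $g(v,b)w_{vc}/H(c,b)$. Choose $M'$ missing exactly $v,b$ in proportion to its weight, and choose $M\sim\nu$ independently. Follow the alternating path from $b$ to $v$, and append $c$. The edges $u_ja_{j-1}$ belong to $M$.

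Suppose that $ua$ is an $M'$-edge of the path. Delete it and switch the part from $b$ to $u$. This is an injection into pairs missing $(u,b)$ and $(v,a)$ respectively. Summing over $v$ bounds the probability of this event by $g(u,b)w_{ua}H(c,a)/H(c,b)$. The same expression bounds the probability that $(u,a)$ is the appended pair. So \eqref{eq:path} fails somewhere with probability at most $2n^2/K$. An atypical edge occurs in $M$ with probability at most $n^2/K$. Some outcome avoids both events.
\end{proof}

\begin{lemma}[Cycles are local]\label{lem:cycle}
For independent $M,M'\sim\nu$, distinct columns $a,a'$ lie on a common cycle of $M\oplus M'$ with probability at most $16H(a',a)$.
\end{lemma}

\begin{proof}
Switch the arc from $a$ to $a'$ that begins with an $M$-edge. It ends with an $M'$-edge. The first edge set now misses $a$ and covers $a'$ twice, and the second misses $a'$ and covers $a$ twice. Mark the moved edge at each doubly covered column, regarding it as attached to a copy of that column. The marks allow the arc to be recovered. So the probability is at most $H(a',a)H(a,a')$.
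\end{proof}

\subsection{The labels of the sweep}\label{sec:labels}

Call a positive function $F$ on the columns \emph{closed} if
\[
 H(c,b)F(b)\le16F(c)\qquad\text{for all }b,c.
\]
Constants are closed, as are the functions $H\sigma$ for positive $\sigma$. A maximum of closed functions is closed.

Put $\tau_i=Q^{-4i}$. The analysis uses exact labels $F_i$, while the algorithm holds estimates $\Gamma_i$. Start with $F_0=\Gamma_0=1$. Phase $i$ defines the \emph{settled} columns $S_i$, the \emph{sources} $\sigma_i$, and the next labels:
\begin{align*}
 S_i&=\{b:\Gamma_i(b)\ge4\tau_i\},&
 R_i(a)&=\max\Bigl\{s_a,\ \max_{b\in S_i}\Gamma_i(b)w_{ba}\Bigr\},\\
 \sigma_i(a)&=Q^3\min\{\tau_i,R_i(a)\},&
 F_{i+1}&=\max\{F_i\one_{S_i},\ H\sigma_i,\ \tau_{i+1}\}.
\end{align*}
The estimates will satisfy
\begin{equation}\label{eq:accurate}
 F_i/2\le\Gamma_i\le2F_i,\qquad\Gamma_{i+1}\ge\Gamma_i\ \text{ on }S_i.
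\end{equation}
Assume this for now. Each statement about $F_{i+1}$ below uses only $\Gamma_0,\dots,\Gamma_i$.

By \eqref{eq:accurate}, $S_i$ and $R_i$ increase with $i$, and the label of a settled column never decreases. We have $F_i\ge2\tau_i$ on $S_i$ and $F_i<8\tau_i$ off $S_i$. Also $H\sigma_i\le16nQ^3\tau_i\le Q^4\tau_i$. Finally,
\begin{equation}\label{eq:persist}
 R_j(b)\ge\tau_j\quad\Longrightarrow\quad F_k(b)\ge\tau_j\ \text{ for all }k>j,
\end{equation}
because $F_{j+1}(b)\ge\sigma_j(b)=Q^3\tau_j$ makes $b$ settled.

Passing to $F_{i+1}$ discards the labels of unsettled columns. The next lemma shows that the new sources make up for every path leaving the settled set.

\begin{lemma}[Validity]\label{lem:closed}
Every $F_i$ is closed.
\end{lemma}

\begin{proof}
Suppose that $F_i$ is closed. Since $H\sigma_i$ and constants are closed, it suffices to prove
\[
 H(c,b)F_i(b)\le(H\sigma_i)(c)\qquad(b\in S_i,\ c\notin S_i).
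\]
By \eqref{eq:typical}, $R_i(b)\ge\Gamma_i(b)w_{bb}\ge\tau_i/Q$. So $\sigma_i(b)\ge Q^2\tau_i$, and we are done if $F_i(b)\le Q^2\tau_i$.

Otherwise take the sequence in Lemma~\ref{lem:path}. Let $j\ge1$ be the first index with $F_i(a_j)\le Q^2\tau_i$, which exists because $F_i(c)<8\tau_i$. Write $u=u_j$ and $a=a_j$. By \eqref{eq:typical}, $H(u,a_{j-1})\ge g(u,a_{j-1})w_{uu}\ge K^{-3}$. Closedness gives $F_i(u)\ge Q^2\tau_i/(16K^3)\ge8\tau_i$, so column $u$ is settled.

Put $\xi=F_i(b)g(u,b)w_{ua}$. The bounds $g(u,b)w_{ua}\le H(a,b)$ and $g(u,b)\le K^2H(u,b)$ give, respectively,
\[
 \xi\le16F_i(a)\le16Q^2\tau_i,\qquad
 \xi\le16K^2F_i(u)w_{ua}\le32K^2R_i(a).
\]
Hence $K\xi\le\sigma_i(a)$. By \eqref{eq:path}, $H(c,b)F_i(b)\le K\xi H(c,a)\le(H\sigma_i)(c)$.
\end{proof}

Each restart inflates the labels by at most $Q^4$, while the threshold falls by $Q^4$. The labels therefore capture half of the true distance.

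\begin{lemma}[Progress]\label{lem:progress}
Put $Y=Hs$. For every $i$,
\[
 Q^{-4}s\le F_i\le\max\{\tau_i,\ Q^4\sqrt Y\}.
\]
\end{lemma}

\begin{proof}
We first show $F_i\le\max\{\tau_i,Q^{4i}Y\}$ by induction. For $b\in S_i$ the hypothesis gives $\Gamma_i(b)\le2Q^{4i}Y(b)$. By \eqref{eq:typical} and Lemma~\ref{lem:switch}(c),
\[
 Y(b)w_{ba}\le K\,H(a,b)Y(b)\le2KY(a).
\]
Since also $s\le Y$, we get $R_i\le4KQ^{4i}Y$. As $HY\le2nY$, it follows that
\[
 H\sigma_i\le8nKQ^{4i+3}Y\le Q^{4i+4}Y,
\]
which completes the induction. Taking the geometric mean with $H\sigma_i\le Q^{4-4i}$ gives $H\sigma_i\le Q^4\sqrt Y$. The upper bound follows by a second induction, since $F_i>\tau_i$ on $S_i$.

For the lower bound, take the least $j$ with $\tau_j\le s_b$, so that $\tau_j\ge Q^{-4}s_b$. If $i\le j$, use $F_i\ge\tau_i$. If $i>j$, use \eqref{eq:persist}.
\end{proof}

Call a column $a$ \emph{live in phase $i$} if $(H\sigma_i)(a)\ge F_{i+1}(a)/Q$. The local chain will visit only live columns.

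\begin{lemma}[Separation of phases]\label{lem:live}
If $a$ is live in phase $i$ and $a'$ is live in phase $k\ge i+8$, then $H(a',a)<Q^{-2}$. In particular, each column is live in at most eight phases.
\end{lemma}

\begin{proof}
We have $(H\sigma_i)(a)\ge Q^{-5}\tau_i$, so $H(a,b)\sigma_i(b)\ge Q^{-5}\tau_i/n$ for some $b$. Using $\sigma_i(b)\le Q^3\tau_i$ gives $H(a,b)\ge16Q^{-9}$. Using $H\le16$ and $\sigma_i(b)\le Q^3R_i(b)$ gives $R_i(b)\ge Q^{-9}\tau_i\ge\tau_{i+3}$. By \eqref{eq:persist} and closedness,
\[
 F_{k+1}(a)\ge Q^{-9}F_{k+1}(b)\ge Q^{-9}\tau_{i+3}\ge\tau_{i+6}\ge Q^8\tau_k.
\]
On the other hand, $F_{k+1}(a')\le Q(H\sigma_k)(a')\le Q^5\tau_k$. Closedness now gives $H(a',a)\le16Q^{-3}$. The last claim follows from $H(a,a)=1$.
\end{proof}

\subsection{Estimating one layer}\label{sec:probe}

A \emph{query} to a perfect matching asks for the partner of one column.

\begin{lemma}[Local probe]\label{lem:probe}
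Let $\sigma>0$, let $U\ge H\sigma$ be closed, and let $U/2\le\Gamma\le2U$. Given $\sigma$, $\Gamma$, and query access to $M\sim\nu$, a randomized \emph{probe} returns $\widehat Y$ with
\[
 \Prb\bigl(|\widehat Y(c)-(H\sigma)(c)|>U(c)/10\bigr)\le1/4\qquad\text{for each }c.
\]
It makes $O(n(H\sigma)(a)/U(a))$ moves at column $a$ in expectation, and queries $a$ only at the first such move. Its time is $O(n)$, plus $O(n)$ per query and $O(\log n)$ per move.
\end{lemma}

\begin{proof}
Multiply $\sigma,U,\Gamma$ by a common factor so that $\sum_c\Gamma(c)=1/100$. Run the following chain on perfect and near-perfect matchings, starting at $M$. In a perfect state, the edge at column $b$ is deleted at rate $\sigma_b/\Gamma(b)$. Otherwise the free row $u$ takes column $a$ at rate $w_{ua}/\Gamma(a)$.

The chain is reversible for the weights $w(M)/\per(w)$, multiplied by $\sigma_b$ when column $b$ is free. Since the rows of $w$ sum to one, the total weight is $\Xi=1+\sum_c(H\sigma)(c)\le1.02$. Let $\pi$ be the normalized law, so that $\nu\le\Xi\pi$. Define $\varphi_c=w_{uc}$ on states with free row $u$, and $\varphi_c=0$ on perfect states. Then $\E_\pi\varphi_c=(H\sigma)(c)/\Xi$.

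Given $f$, put $f_0=\E_\nu f$. Pair a state missing $v,b$ with an independent $M'\sim\nu$, and unwind the path from $v$ to $b$. Switching is a weight-preserving bijection, so given $v,b$ the endpoint has law $\nu$. Thus $\E_\pi[\varphi_c(f-f_0)]$ is a weighted sum of increments of $f$ along unwindings. These have at most $n$ steps each and total weight at most $U(c)$.

In Lemma~\ref{lem:encode} the complement now misses exactly $v,a$. So the move in which $u$ takes $a$ from $M_i$ has weight at most
\[
 \pi(M_i)w_{ua}\sum_vg(v,a)w_{vc}=\pi(M_i)w_{ua}H(c,a)
 \le32U(c)\,\pi(M_i)\frac{w_{ua}}{\Gamma(a)}.
\]
Cauchy--Schwarz gives $|\E_\pi[\varphi_c(f-f_0)]|\le8U(c)\sqrt{n\cE(f,f)}$. The function $\sum_c\varphi_c$ is the indicator of imperfect states, so summing over $c$ gives $|\E_\pi f-f_0|\le\sqrt{n\cE(f,f)}$. Together these bounds yield
\[
 |\Cov_\pi(\varphi_c,f)|\le9U(c)\sqrt{n\cE(f,f)}.
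\]
Let $\widehat Y(c)$ be the average of $\varphi_c$ over time $Cn$. Its accuracy follows from \eqref{eq:average}, Chebyshev's inequality, and $\nu\le\Xi\pi$.

In stationarity, moves at $a$ occur at rate at most $(\sigma_a+(H\sigma)(a))/\Gamma(a)\le4(H\sigma)(a)/U(a)$. The edge at $a$ is unchanged until the first such move, so it need not be queried earlier. Every row that becomes free is the answer to a query. For each such row we build one prefix-sum table and add one contribution to $\widehat Y$, in $O(n)$ time.
\end{proof}

\paragraph{Implementing a phase.}
For $\theta=Q^4\tau_i,\ Q^4\tau_i/2,\ \dots,\ \tau_{i+1}$, consider
\[
 U_\theta=\max\{F_{i+1},\theta\}=\max\{F_i\one_{S_i},\ H\sigma_i,\ \theta\}.
\]
Each $U_\theta$ is closed by Lemma~\ref{lem:closed}. At the first level $H\sigma_i\le\theta$, so $\max\{\Gamma_i\one_{S_i},\theta\}$ approximates $U_\theta$ within a factor two.

Given a factor-two approximation to $U_\theta$, let $\widehat Y$ be the coordinatewise median of $O(\log N)$ probes with source $\sigma_i$. If they use fresh samples, then with high probability
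\begin{equation}\label{eq:median}
 |\widehat Y-H\sigma_i|\le U_\theta/10\le U_{\theta/2}/5.
\end{equation}
Hence $\max\{\Gamma_i\one_{S_i},\widehat Y,\theta/2\}$ approximates $U_{\theta/2}$ within a factor two. The last approximation is $\Gamma_{i+1}$, and it satisfies \eqref{eq:accurate}. A phase uses $J=O(\log^2N)$ probes.

\subsection{Reusing the samples}\label{sec:reuse}

The sweep runs for $I$ phases, where $I=\wtO(n)$ is the first index with $\tau_I\le\eta/4$. It draws eight independent batches of $J$ samples. Phase $i$ uses batch $i\bmod8$, with one sample for each probe. Probes do not alter the stored samples.

For the analysis, stop the sweep and declare failure as soon as \eqref{eq:median} is violated or a probe is about to query a column that is not live. Liveness is determined by $w$ and the history at the start of the phase. With fresh samples, Lemma~\ref{lem:probe} and $U_\theta\ge F_{i+1}$ bound the probability of the second kind of failure by $O(IJn^2/Q)$.

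\begin{lemma}[Reuse]\label{lem:reuse}
The transcript of the stopped sweep is within total variation distance $16IJn^2/Q^2$ of its transcript when every probe receives a fresh sample.
\end{lemma}

\begin{proof}
Condition on a history without failure, just before a probe in phase $k$. Let $M$ be the sample it will use, and let $X$ be the set of columns already queried in $M$. The conditional law of $M$ is $\nu$ conditioned on the known edges at $X$. Every column of $X$ was live in a phase $i\le k-8$.

Draw an independent $M'\sim\nu$. Switch all cycles of $M\oplus M'$ that avoid $X$, and let $M^*$ be the resulting first matching. This is a weight-preserving involution on the pairs whose first member has the known edges. So $M^*$ has the same conditional law as $M$. It differs from $M'$ only on cycles that meet $X$.

Let $\mathcal B$ be the event that some cycle of $M\oplus M'$ contains columns $a,a'$ with $H(a',a)<Q^{-2}$. Outside $\mathcal B$, Lemma~\ref{lem:live} shows that $M^*$ and $M'$ agree at every column live in phase $k$. The stopped probes on $M^*$ and $M'$, run with the same random choices, then coincide.

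Thus the conditional law of this probe is within $\Prb(\mathcal B\mid\text{history})$ of that of a fresh probe. Unconditionally, $M$ and $M'$ are independent samples from $\nu$. Lemma~\ref{lem:cycle} gives $\Prb(\mathcal B)\le16n^2/Q^2$. Coupling the at most $IJ$ probes in order proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sweep}]
By Lemma~\ref{lem:reuse}, the sweep has no failure with high probability. Return $\Gamma=\Gamma_I$.

The first two inequalities of the proposition follow from \eqref{eq:accurate} and Lemmas~\ref{lem:closed} and~\ref{lem:progress}. For the third, $Y=Hs\ge\eta^2/16\ge\tau_I^2$, so $\Gamma\le2Q^4\sqrt Y$. Lemma~\ref{lem:switch}(c) and \eqref{eq:typical} give $Y(u)\le2K\sum_bg(u,b)s_b$. Therefore
\[
 \Bigl(\sum_a\frac{w_{ua}}{\Gamma(a)}\Bigr)^{-1}\le\frac{\Gamma(u)}{w_{uu}}
 \le2Q^5\Bigl(2K\sum_bg(u,b)s_b\Bigr)^{1/2}.
\]

It remains to bound the time. By Lemma~\ref{lem:reuse} we may assume fresh samples, counting a breakdown of the coupling as a failure. If $n_i$ columns are live in phase $i$, its probes take expected time $\wtO(n(1+n_i))$ by Lemma~\ref{lem:probe}. Lemma~\ref{lem:live} gives $\sum_in_i\le8n$, so the total is $\wtO(n^2)$.

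To maintain $R_i$, scan row $b$ when column $b$ is settled and whenever $\Gamma_i(b)$ later changes. From two phases after settlement onward, $F_i(b)\ge Q^8\tau_i$. Then \eqref{eq:median} gives $\widehat Y(b)<F_i(b)/2\le\Gamma_i(b)$, so the estimate no longer changes. Each row is scanned at most three times. All other work is $\wtO(n)$ per phase.
\end{proof}

\section{Discussion and open problems}

Our algorithm separates the permanent into two tasks. A balanced scaling is found once, at a cost that depends only logarithmically on the accuracy. Counting and sampling then cost what they cost for the monomer--dimer model. We leave three questions open.

\paragraph{Near-linear time for every matrix.}
We do not reach $\wtO(n^2)$ in general. At constant accuracy, the only step that exceeds this bound is balancing, which makes $\wtO(\sqrt n)$ passes over the matrix. Can it be done in polylogarithmically many passes? By Theorem~\ref{thm:balance}, finding a bounded scaling of deficit $n^{1-\Omega(1)}$ in time $n^{5/2-\Omega(1)}$ would already lower the exponent.

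\paragraph{General graphs.}
Lemma~\ref{lem:switch}(b) fails on a triangle with large activity, and so does our bound on the jump rate. Does Theorem~\ref{thm:md} hold without bipartiteness? Is there a version of the sweep with blossoms?

\paragraph{Dependence on the entries.}
The algorithm of \cite{CGVY} is strongly polynomial. Ours has a factor $\log\log(4\kappa)$, which comes only from the initial assignment problem. Approximating the permanent of a matrix with entries $n^{-2nc_{ua}}$ determines the optimal value of the assignment problem with integer costs $c_{ua}$. Removing the factor would therefore also give a subcubic bound for that value that is independent of the costs.

\end{document}
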